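# Instability statistics determine mixing rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a $C^\infty$ surface diffeomorphism with a mixing SRB measure, the probability of an anomalously small finite time Lyapunov exponent decays with the same polynomial exponent as time correlations. Artuso and Manchein conjectured this on numerical grounds. The threshold has to be close enough to the Lyapunov exponent, and the observables include functions of the stable and unstable directions, which can be dropped when these directions are continuous. In any dimension we obtain a converse to Young's theorem with no loss of exponent: for a hyperbolic SRB measure, correlations of order $n^{-\xi}$ force a tower with return tail of order $n^{-\xi-1}$.

## I. Introduction

Mixing rates of weakly chaotic systems are hard to obtain, because they are governed by rare orbit segments along which the instability nearly disappears. It is natural to ask whether counting these segments is enough to find the rate. Let $f$ be a smooth map with an ergodic probability measure $\mu$ and largest Lyapunov exponent $\lambda>0$. For a threshold $\tilde\lambda<\lambda$, put

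$$
\lambda_n(x)=\frac1n\log\|Df^n(x)\|,\qquad \mathcal M_{\tilde\lambda}(n)=\mu\{\lambda_n\le\tilde\lambda\}. \tag{1}
$$

The quantity to be compared with (1) is the correlation function

$$
\mathcal C_{\phi,\psi}(n)=\int\phi\,(\psi\circ f^n)\,d\mu-\int\phi\,d\mu\int\psi\,d\mu . \tag{2}
$$

For nonuniformly expanding maps, Alves, Luzzatto and Pinheiro [2] showed that a tail $O(n^{-\xi})$ for the time needed to achieve expansion gives correlations $O(n^{-(\xi-1)})$ (see also [3]). In the other direction, decay of correlations against bounded functions gives large deviations with the same exponent [4,5]. Artuso and Manchein [1] conjectured that the loss of one power is spurious, so that (1) and (2) share their exponent. They extended the conjecture to area-preserving maps, where $n\lambda_n$ is not a Birkhoff sum, and supported it by simulations.

Later rigorous work has kept a loss. Young's theorem [6] derives correlations $O(n^{-\xi})$ from a tower with return tail $O(n^{-\xi-1})$. Starting from correlations $O(n^{-\xi})$, Alves, Freitas, Luzzatto and Vaienti [7] built a tower with tail $O(n^{-\xi+1})$ for nonuniformly expanding maps. For partially hyperbolic diffeomorphisms, Alves and Matias, and then Alves, Matias and Melbourne [8], reached a tail matching the correlation rate. This is still one power short. Hyperbolic SRB measures on surfaces always have towers [9], but that construction gives no rate.

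The exponential regime is better understood. Buzzi, Crovisier and Sarig [10] linked exponential mixing to Pesin blocks through strong positive recurrence, and Luo and Yang [11] established this property for Hölder potentials of small oscillation on surfaces. Gouëzel and Stoyanov [12] had earlier obtained exponential returns to Pesin sets from large deviations.

The main point of this paper is that no power is lost in either direction, and that no dominated splitting is needed. We fix one Markov tower and study its long excursions. On a surface, all but an exponentially small family of them expand more slowly than $\lambda$, so (1) controls the tail of the tower. Conversely, in any dimension, long excursions make a positive contribution to one particular autocorrelation, and this contribution cannot be cancelled. We rely on the coding of [10] and on the continuity theorem for exponents in [13]. Our passage from convergence of exponents to a Pesin block follows an idea of [10].

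The paper is organized as follows. Section II states the results. Sections II A–C describe the tower, its long excursions and the renewal estimates. Sections II D–E prove the theorems, and Section II F applies them to the area-preserving maps considered in [1].

## II. Large deviations and correlation function

Throughout, $f$ is a $C^{1+\alpha}$ diffeomorphism of a closed manifold $M$. The measure $\mu$ is a mixing SRB measure with a positive Lyapunov exponent and no zero exponent. The SRB property is equivalent to the entropy $h(\mu)$ being the sum of the positive exponents [14], and it holds for an invariant smooth volume. On a surface it suffices to assume $\lambda>0$, since Ruelle's inequality for $f^{-1}$ shows that the second exponent $-\lambda'$ satisfies $\lambda'\ge\lambda$.

Let $E^u\oplus E^s$ be the Oseledets splitting. Let $G$ be the compact manifold of triples $(x,E,E')$, where $E,E'\subset T_xM$ have the dimensions of $E^u,E^s$. A *tangent observable* is a Hölder function on $G$, evaluated at $(x,E^u(x),E^s(x))$. Examples are the Hölder functions on $M$, which we call *ordinary observables*, and the local stretching rate

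$$\ell=\log|\det Df|_{E^u}|.$$

We call the splitting *continuous* if $E^u$ and $E^s$ agree almost everywhere with continuous fields on $\operatorname{supp}\mu$. These fields need not be transverse everywhere. We write $S_n\phi=\sum_{j<n}\phi\circ f^j$ and $\bar\phi=\int\phi\,d\mu$.

**Theorem 1.** *Let $M$ be a surface and let $f$ be $C^\infty$. There is $\lambda_*\in(0,\lambda)$ such that, for every $\xi>0$, the following are equivalent:*

* *(a) $\mathcal M_{\tilde\lambda}(n)=O(n^{-\xi})$ for one $\tilde\lambda\in(\lambda_*,\lambda)$;*
* *(b) $\mathcal M_{\tilde\lambda}(n)=O(n^{-\xi})$ for every $\tilde\lambda<\lambda$;*
* *(c) $\mathcal C_{\phi,\psi}(n)=O(n^{-\xi})$ for all tangent observables $\phi,\psi$.*

*Moreover, if $\mathcal M_{\tilde\lambda}(n)\asymp n^{-\xi}$ for some $\tilde\lambda\in(\lambda_*,\lambda)$, there are a tangent observable $u$ and an integer $K$ such that*

$$\max_{n\le k\le Kn}\mathcal C_{u,u}(k)\asymp n^{-\xi}\qquad(n\to\infty).$$

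*If the splitting is continuous, "tangent" may be replaced by "ordinary" throughout.*

In particular, (a) gives the rate $n^{-\xi}$ for all Hölder functions on $M$, with no assumption on the splitting.

The second theorem refers to the return time $R$ of the Young tower of Section II A. This tower does not depend on $\xi$.

**Theorem 2.** *In any dimension, and for every $\xi>0$, statement (c) is equivalent to each of the following:*

* *(d) $\mu\{|S_n\phi/n-\bar\phi|>\delta\}=O(n^{-\xi})$ for every tangent observable $\phi$ and every $\delta>0$;*
* *(e) the probability that $R>n$ is $O(n^{-\xi-1})$.*

*If the splitting is continuous, it suffices to have (c) or (d) for ordinary observables. These statements imply that every open set $U$ has Poincaré recurrence tail*

$$\mu\{x\in U:\ f^jx\notin U\text{ for }1\le j\le n\}=O(n^{-\xi-1}).$$

Below, $\chi_0$ is the smallest modulus of a Lyapunov exponent of $\mu$, and $L=\log\max(\|Df\|_\infty,\|Df^{-1}\|_\infty)\ge\chi_0$. The positive constants $C,c$ may change from line to line and never depend on time.

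### A. Symbolic model: a Young tower

A *$(\chi,\epsilon)$-Pesin block* is a set of points $y$ whose orbits carry invariant splittings such that, for one constant $D$,

$$
\max\big(\|Df^k|_{E^s(f^iy)}\|,\ \|Df^{-k}|_{E^u(f^iy)}\|\big)\le De^{-\chi k+\epsilon|i|}\qquad(k\ge0,\ i\in\mathbb Z). \tag{3}
$$

Take $\chi=\chi_0/2$. We use the coding of Sarig and Ben Ovadia [15], in the form established in [16,10]. In the terminology of [10], it is an irreducible, $\chi$-bornological hyperbolic coding of the Borel homoclinic class of $\mu$.

It consists of an irreducible countable Markov shift $(\Sigma,\sigma)$, in which each symbol has finitely many predecessors and successors, and a Hölder map $\pi:\Sigma\to M$ with $\pi\sigma=f\pi$. It has the following properties.

* **(C1)** $\mu=\pi_*\hat\mu$ for an ergodic measure $\hat\mu$, and $\pi$ preserves the entropy of every invariant probability.
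* **(C2)** There is an invariant splitting $T_{\pi x}M=E^u(x)\oplus E^s(x)$ that is Hölder in $x\in\Sigma$. For every invariant probability, it is almost everywhere the Oseledets splitting into positive and negative exponents.
* **(C3)** There is $\epsilon>0$ such that, for each $(\chi,\epsilon)$-Pesin block $\Lambda$, a finite union of cylinders contains $\pi^{-1}\Lambda$, up to a set that is null for every invariant probability.

By (C2), tangent observables lift to bounded Hölder functions on $\Sigma$, which we denote by the same letters. Ruelle's inequality gives $h(\hat\nu)\le\int\ell\,d\hat\nu$ for every invariant $\hat\nu$, with equality for $\hat\mu$. Thus $\hat\mu$ is an equilibrium state of $-\ell$, with zero pressure.

By [17], $\hat\mu$ then has full support, and its transfer operator on the one-sided shift is

$$\mathcal Lv(x)=\sum_{\sigma y=x}g(y)v(y),\qquad g=e^{-\ell^+}H/H\circ\sigma .$$

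Here $\ell^+$ is a one-sided Hölder function cohomologous to $\ell$, and $\log H$ is uniformly Hölder on one-symbol cylinders. Hence, for some $\rho<1$, the weight $g_n$ of any inverse branch of $\sigma^n$ satisfies

$$
|\log g_n(x)-\log g_n(y)|\le C\rho^s\quad\text{if $x,y$ share their first $s\ge1$ symbols.} \tag{4}
$$

In particular, the probability of a prescribed continuation, given $x_0\dots x_n$, is within a constant factor of its probability given $x_n$ alone.

Fix a symbol $a$. Let $Y=[a]=\{x_0=a\}$, which is compact, and let $R$ be the first return time to $Y$. The induced map has full branches and bounded distortion. This is our tower.

A *loop* is a word $w$ that starts with $a$, contains no other $a$, and can be followed by $a$. Its length is $|w|$ and its weight is $p(w)=\hat\mu[wa]$. For a Hölder function $\phi$, let $\phi(w)$ be its average on the periodic orbit $w^\infty$. Hölder continuity and (4) give

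$$
S_{|w|}\phi=|w|\phi(w)+O(1)\ \text{ on }[wa],\qquad p(w)\asymp e^{-|w|\ell(w)}. \tag{5}
$$

The sets $\sigma^j[wa]$, $0\le j<|w|$, partition $\Sigma$ up to a null set. Put $\tau(x)=\min\{j\ge0:x_j=a\}$ and

$$
t_n=\hat\mu(Y\cap\{R>n\})=\hat\mu\{\tau=n\},\qquad \mathcal T(n)=\hat\mu\{\tau>n\}=\sum_{k>n}t_k . \tag{6}
$$

Since $t_n$ is nonincreasing, $t_n\le2\mathcal T(\lfloor n/2\rfloor)/n$. Therefore (e) is equivalent to $\mathcal T(n)=O(n^{-\xi})$.

### B. Long excursions: the loss of hyperbolicity

Call a family of loops *negligible* if the total weight of its members of length $n$ is $O(e^{-cn})$ for some $c>0$.

For $N\ge1$, define continuous functions on $G$ by

$$A_N=\frac1N\log\|Df^{-N}|_E\|,\qquad B_N=\frac1N\log\|Df^N|_{E'}\|.$$

Choose a smooth $u_N:G\to[0,1]$ that equals $1$ where $\max(A_N,B_N)\ge-\frac34\chi_0$ and equals $0$ where $\max(A_N,B_N)\le-\frac78\chi_0$. Oseledets' theorem gives $\bar u_N\to0$, and by construction

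$$
\max(A_N,B_N)\le-\tfrac34\chi_0+2Lu_N . \tag{7}
$$

With $\epsilon$ from (C3), set

$$\theta=\frac{\min(\epsilon,\chi_0/4)}{16L}.$$

It is essential that $\theta$ does not depend on $N$.

**Lemma 1.** *If a family $W$ of loops is not negligible, there are ergodic measures $\hat\nu_k$ on $\Sigma$ such that:*

1. *for every Hölder $\phi$, the integral $\int\phi\,d\hat\nu_k$ is within $o(1)$ of a convex combination of the numbers $\phi(w)$, $w\in W$;*
2. *$h(\hat\nu_k)-\int\ell\,d\hat\nu_k\to0$;*
3. *$\liminf_k\int u_N\,d\hat\nu_k\ge\theta$ for every $N$.*

*Proof.* There are $n_k\to\infty$ such that the loops of $W$ of length $n_k$ have total weight $P_k=e^{-o(n_k)}$. Concatenate them independently, with probabilities $p(w)/P_k$, and place the origin uniformly within a loop. This defines an ergodic measure $\hat\nu_k$. Item 1 follows from (5). So does item 2, because

$$
n_kh(\hat\nu_k)=-\sum_w\frac{p(w)}{P_k}\log\frac{p(w)}{P_k}=n_k\int\ell\,d\hat\nu_k+\log P_k+O(1).
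$$

We next show that $\hat\nu_k[b]\to0$ for every symbol $b$. For $b=a$ this measure is $1/n_k$. For $b\ne a$, fix a path of $r$ steps from $b$ to $a$. By (4), at each visit to $b$ this path is followed with conditional $\hat\mu$-probability at least some $c_b>0$.

Consider the visits to $b$ numbered $1,r+1,2r+1,\dots$, which are at least $r$ steps apart. They show that the loops with more than $jr$ visits to $b$ have total weight at most $(1-c_b)^j$. So, for any $\gamma>0$, the loops in which $b$ has frequency above $\gamma$ are negligible. Since $P_k=e^{-o(n_k)}$, we get $\limsup_k\hat\nu_k[b]\le\gamma$, as required.

Finally, fix $N$ and suppose that $\int u_N\,d\hat\nu_k\le\theta$. By the maximal ergodic inequality for $\sigma$ and $\sigma^{-1}$, on a set of $\hat\nu_k$-measure at least $1/2$ we have

$$\sum_{|j|\le m}u_N(\sigma^jx)\le8\theta(m+1)\qquad\text{for all }m\ge0 .$$

Cut an orbit segment of length $m$ into blocks of length $N$ and two shorter end pieces, and average over the $N$ possible offsets. This gives

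$$\log\|Df^m|_{E^s(x)}\|\le\sum_{j<m}B_N(\sigma^jx)+3NL .$$

By (7), on the above set and for all $i\in\mathbb Z$, $m\ge0$,

$$\log\|Df^m|_{E^s(\sigma^ix)}\|\le-\tfrac34\chi_0m+16L\theta(|i|+m+1)+3NL .$$

The same bound holds for $Df^{-m}|_{E^u}$. Hence $\pi x$ satisfies (3) with $D=e^{3NL+\epsilon}$.

By (C3), a finite union of cylinders that does not depend on $k$ has $\hat\nu_k$-measure at least $1/2$. This is impossible for large $k$, which proves item 3. ∎

**Lemma 2.** *For every $\omega>0$ there is a tangent observable $u$, with $0\le u\le1$ and $\bar u\le\omega$, such that every loop $w$ outside a negligible family satisfies*

$$
\sum_{j=1}^{|w|-1}u(\sigma^jx)\ge\frac{\theta|w|}4\qquad\text{for all }x\in[wa]. \tag{8}
$$

*If the splitting is continuous, $u$ can be chosen ordinary.*

*Proof.* Choose $N$ with $\bar u_N\le\omega/2$. By items 1 and 3 of Lemma 1, the loops with $u_N(w)\le\theta/2$ are negligible. Let $u$ be any observable with values in $[0,1]$ that is within $\min(\omega/2,\theta/6)$ of $u_N$ on $\Sigma$. The remaining loops have $u(w)\ge\theta/3$, so (5) gives (8) once $|w|$ is large.

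In general we take $u=u_N$. If the splitting is continuous, the fields in (C2) are everywhere the lifts of the continuous fields, because $\hat\mu$ has full support. Then $u_N$ is the lift of a continuous function on $\operatorname{supp}\mu$, and we approximate it uniformly by a smooth function on $M$. ∎

The next lemma supplies the extra power of $n$. An excursion of length $r$ is seen by a number of time windows proportional to $r$.

**Lemma 3.** *Let $0<\zeta<1/2$ and let $D_m\subset\Sigma$ be measurable sets. Suppose that every loop $w$ outside a negligible family satisfies $\sigma^j[wa]\subset D_m$ whenever $0\le j\le\zeta|w|$ and $(1-\zeta)|w|\le m\le|w|$. Then*

$$
\mathcal T(n)\le C\sum_{m\ge n/2}\frac{\hat\mu(D_m)}m+Ce^{-cn}. \tag{9}
$$

*Proof.* Let $p_r$ be the total weight of the nonexceptional loops of length $r$. The levels of the tower are disjoint, so

$$\hat\mu(D_m)\ge\sum_{r:\ (1-\zeta)r\le m\le r}\zeta rp_r .$$

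Divide by $m$ and sum over $m\ge n/2$. Each $r>n$ occurs for at least $\zeta r$ values of $m\le r$, so the sum is at least $\zeta^2\sum_{r>n}rp_r$. On the other hand, $\mathcal T(n)\le\sum_{r>n}rp_r+Ce^{-cn}$. ∎

### C. Renewal estimates: from excursions to correlations

This part uses the operator renewal theory of Sarig and Gouëzel [18] and the moment method of Melbourne [4]. We need error terms smaller than $\mathcal T$ itself.

**Lemma 4.** *Assume $\mathcal T(n)=O(n^{-\eta})$ with $\eta>0$. Put $\kappa=\frac12\min(\eta,1)$ and $q=\eta+1$. For tangent observables $\phi,\psi$ of zero mean and for $\delta>0$,*

$$
\mathcal C_{\phi,\psi}(n)=\int_{\tau>n}\phi\,(\psi\circ\sigma^n)\,d\hat\mu+O(n^{-\eta-\kappa}), \tag{10}
$$

$$
\mu\{|S_n\phi|>\delta n\}^{1/q}\le\frac Cn\sum_{k=1}^n\mathcal T(k)^{1/q}+Cn^{-(\eta+\kappa)/q}. \tag{11}
$$

*Proof.* We first assume that $\Sigma$ is aperiodic. In that case the argument applies to all bounded Hölder functions on $\Sigma$ of zero mean.

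*One-sided functions.* Let $v,v'$ be functions of zero mean on the one-sided shift. Assume that $v'$ is bounded, and that $v$ is bounded and Lipschitz for the metric $\rho^s$ of (4), with norm $\|v\|$. We claim that

$$
\Big|\int_{\tau\le n}v\,(v'\circ\sigma^n)\,d\hat\mu\Big|\le C\|v\|\,\|v'\|_\infty\,n^{-\eta-\kappa}. \tag{12}
$$

Normalize both norms to $1$. Let $\mathcal B$ be the space of Lipschitz functions on $Y$ for the metric $\rho^{s'}$, where $s'$ counts common initial loops. Put $T_k=1_Y\mathcal L^k1_Y$ and $\Pi V=\big(\int_YV\,d\hat\mu\big)1_Y$.

The induced map is a full-branch Gibbs–Markov map with aperiodic return time, and $t_k=O(k^{-\eta-1})$. In this situation Gouëzel's Theorem 1.1 [18] states that

$$T_k=(1+\mathcal T(k))\Pi+E_k,$$

where $\|E_k\|_{\mathcal B}$ is $O(k^{-2\eta})$, $O(k^{-2}\log k)$ or $O(k^{-\eta-1})$ according as $\eta<1$, $\eta=1$ or $\eta>1$. In all cases it is $O(k^{-\eta-\kappa})$.

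Let $V_i=\mathcal L^i(1_{\tau=i}v)$. This function is supported on $Y$, and (4) gives $\|V_i\|_{\mathcal B}\le Ct_i$. Decomposing according to the first and last visits to $Y$, we see that the integral in (12) equals

$$\sum_{i+k+j=n}\int_{Y\cap\{R>j\}}(T_kV_i)\,(v'\circ\sigma^j)\,d\hat\mu .$$

Convolution with a sequence that is $O(n^{-\eta-1})$ preserves the bound $O(n^{-\eta-\kappa})$. So the terms containing $E_k$ contribute $O(n^{-\eta-\kappa})$.

For the remaining terms, put

$$\beta_i=\int V_i\,d\hat\mu,\qquad \beta'_j=\int_{Y\cap\{R>j\}}v'\circ\sigma^j\,d\hat\mu,\qquad \tilde\beta_i=\sum_{l\le i}\beta_l .$$

The sequences $\beta$ and $\beta'$ are $O(n^{-\eta-1})$. Each sums to zero, because $v$ and $v'$ have zero mean. Thus $\tilde\beta_n=O(n^{-\eta})$. Moreover,

$$(1-z)\sum_k(1+\mathcal T(k))z^k=1+\mathcal T(0)-\sum_{k\ge1}t_kz^k .$$

The remaining terms are therefore the convolution of $\tilde\beta*\beta'$ with a sequence that is $O(n^{-\eta-1})$. Finally,

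$$
(\tilde\beta*\beta')_n=\sum_{j\le n/2}(\tilde\beta_{n-j}-\tilde\beta_n)\beta'_j-\tilde\beta_n\sum_{j>n/2}\beta'_j+\sum_{n/2<j\le n}\tilde\beta_{n-j}\beta'_j .
$$

This is $O\big(n^{-\eta-1}\sum_{j=1}^nj^{-\eta}+n^{-2\eta}\big)=O(n^{-\eta-\kappa})$, which proves (12).

*Two-sided functions.* Taking differences of conditional expectations, write $\phi=\sum_{j\ge0}\phi_j$. Here $\phi_j$ has zero mean, depends only on $x_{-j},\dots,x_j$, and satisfies $\|\phi_j\|_\infty\le C\rho_0^j$ for some $\rho_0<1$. Do the same for $\psi$. We may take $\rho$ so close to $1$ that $\rho^2>\rho_0$. Then $\phi_j\circ\sigma^j$ is one-sided, with norm at most $C(\rho_0/\rho^2)^j$.

For $k\le n/2$, apply (12) to $\phi_j\circ\sigma^j$ and $\psi_k\circ\sigma^k$ at time $n+j-k$. This gives (10) for $\phi_j,\psi_k$, except that the domain of integration is the set of points avoiding $Y$ during $[-j,n-k]$. That set differs from $\{\tau>n\}$ by measure at most $(j+k)t_{n-k}$. The errors are summable in $j$ and $k$, and the terms with $k>n/2$ are exponentially small. This proves (10).

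*Large deviations.* Approximate $\phi$ uniformly within $\delta/2$ by a function $v$ of zero mean that depends on finitely many coordinates. After a shift, $v$ is one-sided. Testing (12) against the centered sign of $\mathcal L^kv$ gives

$$\|\mathcal L^kv\|_q^q\le C\|\mathcal L^kv\|_1\le C\big(\mathcal T(k)+k^{-\eta-\kappa}\big).$$

Rio's inequality [19], in the form used in [4], states that

$$\|S_nv\|_{2q}^2\le C_q\,n\,\|v\|_\infty\sum_{k=0}^{n-1}\|\mathcal L^kv\|_q .$$

Since $(\eta+\kappa)/q<1$, Markov's inequality gives (11).

*Periodic case.* Suppose that $\Sigma$ has period $d$. Since $\mu$ is ergodic for $f^d$, the normalized restriction of $\hat\mu$ to each cyclic class projects onto $\mu$. So $\phi$ and $\psi$ have zero mean on each class.

Apply the aperiodic case to $\sigma^d$ on the class containing $Y$. For (10) use the functions $\phi\circ\sigma^i$ and $\psi\circ\sigma^{i'}$ with $0\le i,i'<d$, and for (11) use $S_d\phi$. Moving the ends of a time interval by fewer than $d$ steps changes the integral in (10) by $O(n^{-\eta-1})$ and the sum in (11) by $O(1)$. ∎

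### D. Systems of any dimension: proof of Theorem 2

If (e) holds, Lemma 4 with $\eta=\xi$ gives (c) and (d).

Take $u$ from Lemma 2 with $\bar u\le\theta/10$. By (8), Lemma 3 applies with $\zeta=\theta/40$ and $D_m=\{S_mu\ge\theta m/5\}$. Thus

$$
\mathcal T(n)\le C\sum_{m\ge n/2}\frac1m\,\mu\Big\{\frac{S_mu}m-\bar u\ge\frac\theta{10}\Big\}+Ce^{-cn}. \tag{13}
$$

This shows that (d) implies (e).

To show that (c) implies (e), set $K=\lceil128/\theta^2\rceil$. We claim that, if $\mathcal T(n)=O(n^{-\eta})$, then every $u$ given by Lemma 2 satisfies

$$
\mathcal T(Km)\le K\max_{m\le n\le Km}\mathcal C_{u,u}(n)+2K\bar u\,\mathcal T(m)+O(m^{-\eta-\kappa}). \tag{14}
$$

Let $w$ be a loop of length $r\ge Km$ that satisfies (8). For $x\in[wa]$ write $z_j=u(\sigma^jx)\in[0,1]$. Cut $\{1,\dots,r-1\}$ into at most $2r/(Km)$ intervals $I$, each of length at most $Km$. By the Cauchy–Schwarz inequality,

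$$\sum_I\Big(\sum_{j\in I}z_j\Big)^2\ge\Big(\frac{\theta r}4\Big)^2\frac{Km}{2r}\ge4mr .$$

The ordered pairs of indices at distance less than $m$ contribute at most $2mr$ to the left side. Hence

$$\sum_{n=m}^{Km-1}\ \sum_{j=1}^{r-1-n}z_jz_{j+n}\ge mr .$$

The set $\{\tau>n\}$ consists of the levels $1\le j\le r-1-n$ of the tower. Integrating over these loops, we obtain

$$\sum_{n=m}^{Km-1}\int_{\tau>n}u\,(u\circ\sigma^n)\,d\hat\mu\ge m\big(\mathcal T(Km)-Ce^{-cm}\big).$$

On the other hand, $(u-\bar u)(u\circ\sigma^n-\bar u)\ge u\,(u\circ\sigma^n)-2\bar u$. So (10) gives

$$\int_{\tau>n}u\,(u\circ\sigma^n)\,d\hat\mu\le\mathcal C_{u,u}(n)+2\bar u\,\mathcal T(n)+O(n^{-\eta-\kappa}).$$

The last two inequalities prove (14).

Now assume (c), and fix $u$ with $\bar u\le\min(\theta/10,\,K^{-\xi-1}/4)$. Chebyshev's inequality and (13) give $\mathcal T(n)=O(n^{-\eta})$ for $\eta=\min(\xi,1/2)$.

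Suppose this bound is known for some $\eta<\xi$, and let $\eta'=\min(\xi,\eta+\kappa)$. By (14), the numbers $y_j=K^{j\eta'}\mathcal T(K^j)$ satisfy $y_{j+1}\le y_j/2+C$, so they are bounded. Since $\mathcal T$ is monotone, $\mathcal T(n)=O(n^{-\eta'})$. The increment $\kappa$ does not decrease as $\eta$ grows, so finitely many steps reach $\eta=\xi$. This is (e).

Both converse implications used only the observable $u$, which is ordinary when the splitting is continuous.

Finally, let $U$ be open with $\mu(U)>0$. Apply (d) to a smooth function $0\le\phi\le1_U$ of positive mean. The set of points that avoid $U$ for $n$ steps then has measure $O(n^{-\xi})$. As in (6), this measure is the tail sum of the nonincreasing recurrence tail of $U$, which is therefore $O(n^{-\xi-1})$. ∎

### E. Two-dimensional systems: proof of Theorem 1

Theorem 2 does not yet give Theorem 1. Hypothesis (a) concerns a single threshold, deviations on one side only, and a quantity that is not additive. We bridge the gap with two known results for $C^\infty$ surface diffeomorphisms.

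* **(S1)** [13, Theorem C and the remark after it] Let ergodic measures $\nu_k$ converge weakly to $\nu$. Suppose their entropies converge to $h_\infty>0$ and their largest exponents converge to $l>0$. Then $\nu=(1-\beta)\mu_0+\beta\mu_1$, with $0<\beta\le1$ and invariant probabilities $\mu_0,\mu_1$. The largest exponent is positive $\mu_1$-almost everywhere, its average $\lambda(\mu_1)$ satisfies $l=\beta\lambda(\mu_1)$, and $h_\infty\le\beta h(\mu_1)$.
* **(S2)** [20,16] A transitive compact invariant set supports at most one SRB measure with positive exponent.

On a surface $\chi_0=\lambda$. Set

$$\delta_0=\frac{\theta\lambda^2}{100L},\qquad\lambda_*=\lambda-\delta_0>0 .$$

**Lemma 5.** *The loops with $\ell(w)\ge\lambda_*$ are negligible.*

*Proof.* Suppose not. Take $\hat\nu_k$ from Lemma 1 and put $\nu_k=\pi_*\hat\nu_k$. Along a subsequence, $\nu_k\to\nu$, and by items 1 and 2 the entropies and the largest exponents tend to a common limit $l\ge\lambda-\delta_0$.

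By (S1), $h(\mu_1)\ge\lambda(\mu_1)$. Together with Ruelle's inequality, this shows that almost every ergodic component of $\mu_1$ is SRB. These components live on $\pi$'s image closure, which lies in the transitive set $\operatorname{supp}\mu$ because $\hat\mu$ has full support. So (S2) gives $\mu_1=\mu$. Hence

$$
\nu=(1-\beta)\mu_0+\beta\mu,\qquad 1-\beta=1-l/\lambda\le\delta_0/\lambda . \tag{15}
$$

Put $\lambda'_N=\frac1N\log\|Df^{-N}\|$. Choose $N$ so large that $\int(\lambda_N-\lambda)_+\,d\mu$ and $\int(\lambda_N'-\lambda')_+\,d\mu$ are both at most $\delta_0$. The integrands are continuous and bounded by $L$. By (15), their $\nu_k$-integrals have limits at most $\delta_0+L\delta_0/\lambda$.

Since $E^u$ and $E^s$ are lines, we have

$$-A_N\le\lambda_N\circ f^{-N}\circ\pi,\qquad -B_N\le\lambda'_N\circ f^N\circ\pi .$$

The integrals of the left sides are the moduli of the two exponents of $\nu_k$. The exponents add up to the integral of $\log|\det Df|$, a continuous function bounded in modulus by $2L$. Using (15) again,

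$$\lim_k\int(-A_N)\,d\hat\nu_k\ge\lambda-\delta_0,\qquad \lim_k\int(-B_N)\,d\hat\nu_k\ge\lambda'-\delta_0-4L\delta_0/\lambda .$$

If $X\le Z$ and $s$ is a constant, then $\int(s-X)_+\le s-\int X+\int(Z-s)_+$. Apply this with $(X,s)=(-A_N,\lambda)$ and $(X,s)=(-B_N,\lambda')$ to get

$$\limsup_k\int\big[(\lambda+A_N)_++(\lambda'+B_N)_+\big]\,d\hat\nu_k\le4\delta_0+\frac{6L\delta_0}\lambda\le\frac{10L\delta_0}\lambda .$$

The bracket is at least $\lambda/8$ wherever $u_N>0$. Therefore

$$\limsup_k\int u_N\,d\hat\nu_k\le\frac{80L\delta_0}{\lambda^2}<\theta ,$$

which contradicts item 3 of Lemma 1. ∎

Let $w$ be a loop of length $r$ with $\ell(w)<\lambda_*$, and let $x\in[wa]$. By (5), $\|Df^r|_{E^u(x)}\|\le Ce^{\lambda_*r}$. The periodic orbit $w^\infty$ contracts $E^s$, so (5) also gives $\|Df^r|_{E^s(x)}\|\le C$. The angle between the two lines is bounded below on the compact set $Y$. Hence $\|Df^r(\pi x)\|\le Ce^{\lambda_*r}$.

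For $0\le j\le\zeta r$ and $(1-\zeta)r\le m\le r$, each end of $[j,j+m]$ is within $\zeta r$ of the corresponding end of $[0,r]$. Thus

$$\log\|Df^m(f^j\pi x)\|\le\lambda_*r+2L\zeta r+C .$$

Given $\tilde\lambda\in(\lambda_*,\lambda)$, the right side is at most $\tilde\lambda m$ if $\zeta$ is small and $r$ is large. Lemmas 3 and 5 now give the basic inequality

$$
\mathcal T(n)\le C\sum_{m\ge n/2}\frac{\mathcal M_{\tilde\lambda}(m)}m+Ce^{-cn}. \tag{16}
$$

So (a) implies (e), and hence (c) by Theorem 2. Statement (c) implies (d), which implies (b) because $n\lambda_n\ge S_n\ell$ and $\bar\ell=\lambda$. Clearly (b) implies (a).

It remains to prove the lower bound. Suppose $\mathcal M_{\tilde\lambda}(n)\asymp n^{-\xi}$. By (16), $\mathcal T(n)\le c_2n^{-\xi}$ for some $c_2$. Apply (11) to $\ell-\lambda$ with $\eta=\xi$, and split the sum at $k=\gamma n$:

$$cn^{-\xi/q}\le C\gamma^{1-\xi/q}n^{-\xi/q}+C\,\mathcal T(\lfloor\gamma n\rfloor)^{1/q}+o(n^{-\xi/q}).$$

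Fixing a small $\gamma$, we find $c_1>0$ such that $\mathcal T(n)\ge c_1n^{-\xi}$ for large $n$.

Choose $u$ in Lemma 2 with $2K\bar uc_2\le c_1K^{-\xi}/2$. Then (14), with $\eta=\xi$, gives

$$\max_{m\le n\le Km}\mathcal C_{u,u}(n)\ge cm^{-\xi}$$

for large $m$. The matching upper bound is (c). When the splitting is continuous, $u$ is ordinary, and Theorem 2 needs (c) only for ordinary observables. ∎

Inequality (16) is not restricted to power laws. For example, if $\mathcal M_{\tilde\lambda}$ decays exponentially for one $\tilde\lambda\in(\lambda_*,\lambda)$, then the tower has an exponential tail.

### F. Area-preserving maps: two examples

The first example is the intermittent torus map studied in [1],

$$y'=y+F(x),\qquad x'=x+y'\pmod{2\pi},\qquad F(x)=x-\sin x .$$

It is mixing and has a positive exponent with respect to area [21].

Its splitting is continuous, although the two directions meet at the origin. Indeed, the derivative acts on slopes $s\ge0$ by $s\mapsto(s+F')/(1+s+F')$, and its inverse acts on slopes $-s\le0$ by $s\mapsto s/(1+s)+F'$. Since $0\le F'\le2$, both maps preserve $[0,3]$. Both send an interval of length $d$ to one of length at most $d/(1+d)$. The iterated cones therefore shrink uniformly to continuous line fields, and by Oseledets' theorem these are $E^u$ and $E^s$ almost everywhere.

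Theorem 1 thus applies with ordinary observables. For every $\tilde\lambda\in(\lambda_*,\lambda)$, the decay exponent of $\mathcal M_{\tilde\lambda}$ equals the exponent of correlation decay, which Eslami and Liverani [22] showed to be $3$. This accounts for the value $3.05\pm0.05$ reported in [1].

The second example is any $C^\infty$ area-preserving map with a mixed phase space, such as the modified standard maps of [1]. Consider an ergodic component of positive area and positive exponent. By Pesin's theorem [23], it splits into finitely many pieces on which a power of the map is mixing. Theorem 1 applies to that power on each piece, with no information about the surrounding islands.

On such a piece, (a) gives correlations $O(n^{-\xi})$ and Poincaré recurrences $O(n^{-\xi-1})$. This is the relation between exponents used in [1]. We make no claim about the existence of such components or about a universal value of $\xi$.

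## III. Conclusions

For smooth surface diffeomorphisms, the lower tail of the finite time Lyapunov exponent determines the polynomial mixing rate exactly. In any dimension, large deviations, correlations and the return tail of a Young tower carry the same information, with the shift of one power given by Young's theorem and no further loss.

Three questions remain open here. We prove that (a) implies (c) only for thresholds above $\lambda_*$, whereas the reverse implication holds for every threshold. When the splitting is discontinuous, we do not know whether decay of correlations for ordinary observables alone implies (a). Finally, our proofs concern diffeomorphisms, so they do not cover noninvertible or singular maps such as the Pikovsky map of [1].
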